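\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\medskip}

\title{Edge-colouring in the plane and the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $d$-graph is a $d$-regular graph in which at least $d$ edges leave every odd set of vertices.
Seymour conjectured that planar $d$-graphs are $d$-edge-colourable, and Chudnovsky, Edwards and Seymour reached the case $d=8$.
We study two companion conjectures of Seymour.
The generalized Berge--Fulkerson conjecture says that every $d$-graph has $2d$ perfect matchings covering each edge twice; we prove it in the projective plane, for all $d$.
The exact conjecture gives the chromatic index of every planar multigraph, regular or not; we reduce it to the cases with at most $48$ colours.
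Both results rest on a recolouring theorem for planar graphs, from which we also deduce the conjecture on planar $d$-graphs for every $d$.
\end{abstract}

\section{Introduction}

How far does the four-colour theorem extend, when it is read as a statement about edge-colouring?

Our graphs are finite, and parallel edges are allowed; loops occur only in dual graphs.
For $X\subseteq V(G)$, the {\em cut} $\delta_G(X)=\delta(X)$ is the set of edges with exactly one end in $X$.
We call $X$ {\em connected} if it induces a connected subgraph.
A {\em $d$-graph} is a $d$-regular graph with $|\delta(X)|\ge d$ whenever $|X|$ is odd.
Every $d$-edge-colourable $d$-regular graph is a $d$-graph, and Seymour proposed the converse for planar graphs (see~\cite{ces}).

\begin{thm}\label{conjreg}
{\bf Conjecture.} Every planar $d$-graph is $d$-edge-colourable.
\end{thm}

This is easy for $d\le 2$. The further cases in the literature are:
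\begin{itemize}
\item $d=3$, which is equivalent to the four-colour theorem~\cite{ah,rsst};
\item $d=4$ and $d=5$, due to Guenin~\cite{guenin};
\item $d=6$, due to Dvo\v{r}\'ak, Kawarabayashi and Kr\'al'~\cite{dkk};
\item $d=7$, due to Chudnovsky, Edwards, Kawarabayashi and Seymour~\cite{ceks};
\item $d=8$, due to Chudnovsky, Edwards and Seymour~\cite{ces}.
\end{itemize}

One can try to drop either planarity or regularity. Without planarity the Petersen graph is a counterexample, and the expected answer is the {\em generalized Berge--Fulkerson conjecture}~\cite{multi}.

\begin{thm}\label{conjbf}
{\bf Conjecture.} Every $d$-graph has a list of $2d$ perfect matchings such that each edge belongs to exactly two of them.
\end{thm}

To drop regularity, say that $G$ is {\em $k$-sparse} if its maximum degree is at most $k$ and every odd set $X$ of vertices spans at most $k(|X|-1)/2$ edges.
This is necessary for $k$-edge-colourability. Seymour's {\em exact conjecture}~\cite{exact} is the following.

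\begin{thm}\label{conjexact}
{\bf Conjecture.} Every $k$-sparse planar graph is $k$-edge-colourable.
\end{thm}

For graphs in the projective plane, the case $d=3$ of \ref{conjbf} follows from the computer-assisted classification of projective-planar snarks by Inoue, Kawarabayashi, Miyashita, Mohar and Sonobe~\cite{inoue}.
Conjecture~\ref{conjexact} is known for series-parallel graphs~\cite{sp}, for a further class of planar graphs treated by Marcotte~\cite{marcotte}, and for simple graphs when $k\ge 7$~\cite{sz,zhang}.
The Goldberg--Seymour theorem~\cite{cjz} gives $k+1$ colours for all $k$-sparse graphs.
Our main results are the next two.

\begin{thm}\label{proj}
For every $d$, every $d$-graph that can be drawn in the projective plane has a list of $2d$ perfect matchings such that each edge belongs to exactly two of them.
\end{thm}

\begin{thm}\label{exact}
Let $k\ge 49$. If every $(k-1)$-sparse planar graph is $(k-1)$-edge-colourable, then every $k$-sparse planar graph is $k$-edge-colourable.
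Hence \ref{conjexact} is equivalent to its cases with $k\le 48$.
\end{thm}

For each $d\ge 3$, covering the edges twice in \ref{proj} cannot be improved to covering them once.
Take the Petersen graph, which is projective-planar, and add $d-3$ copies of a perfect matching $M$.
The result is a $d$-graph. It is not $d$-edge-colourable, since every perfect matching has an even number of edges in a five-edge cycle disjoint from $M$.

We do not prove \ref{conjexact} itself. The cases left by \ref{exact} include Gr\"otzsch's conjecture (for $k=3$; see~\cite{cs}) and Vizing's planar graph conjecture (for $k=6$).
For regular graphs, however, the same method works as soon as $d\ge 9$, which is where the known cases stop. So we obtain the following, which is needed for \ref{proj}.

\begin{thm}\label{reg}
For every $d$, every planar $d$-graph is $d$-edge-colourable.
\end{thm}

The framework of the proof is Guenin's~\cite{guenin}, in the form given in~\cite{ces}.
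One alters a counterexample along a path with three edges, colours the result, and finds that each colour is obstructed by a cut, its ``mate''.
Earlier papers use the mates to find large regions, and then discharge. We show instead that, when six colours are available, Kempe changes can destroy all the mates of one colour.
Exchanging two colours on one side of a mate already occurs in~\cite{ces}, in the treatment of their Conf(14). The new ingredient is \ref{sector}, which deals with mates that cross.

Sections 2--4 prove \ref{reg}, assuming the cases $d\le 8$. Section 5 proves \ref{proj}, and Section 6 proves \ref{exact}.

\section{A short unavoidable list}

In Sections 2 and 4 we fix $d\ge 9$ and assume that \ref{conjreg} holds for $d-1$.
A {\em smallest counterexample} is a planar $d$-graph that is not $d$-edge-colourable and, subject to that, has as few vertices as possible.
We quote statement 2.1 of~\cite{ces}, which is proved there for all $d$.

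\begin{thm}\label{basic}
Let $G$ be a smallest counterexample. Then its underlying simple graph is three-connected, and $|\delta(X)|\ge d+2$ for every odd set $X$ with $3\le |X|\le |V(G)|-3$.
\end{thm}

We draw $G$ in the plane with parallel edges side by side. By a {\em region} of $G$ we mean a region of the underlying simple graph.
A {\em triangle}, {\em square} or {\em pentagon} is a region of length three, four or five.
The {\em multiplicity} $m(uv)$ is the number of edges between $u$ and $v$, and $m(r)$ is the sum of the multiplicities around a region $r$.
We need four configurations.
\begin{itemize}
\item[]{\bf Conf(1):} An edge of multiplicity at least four.
\item[]{\bf Conf(2):} A triangle or square with an edge of multiplicity three.
\item[]{\bf Conf(3):} A triangle with multiplicities $2,2,2$; or, when $d=9$, with multiplicities $2,2,1$.
\item[]{\bf Conf(4):} When $d=9$, a pentagon $r$ with $m(r)\ge 14$.
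\end{itemize}

\begin{thm}\label{unav}
Every smallest counterexample contains one of Conf(1)--Conf(4).
\end{thm}
\Proof
Suppose that $G$ contains none. As in~\cite{ces}, give a region $r$ of length $\ell$ the charge $d-d\ell/2+m(r)$.
Since $G$ is $d$-regular, Euler's formula shows that the charges sum to $2d$.

A triangle has $m(r)\le 5$, and $m(r)\le 4$ if $d=9$, so its charge $m(r)-d/2$ is at most zero.
A square has $m(r)\le 8$, so its charge $m(r)-d$ is negative.
A pentagon has $m(r)\le 15$, and $m(r)\le 13$ if $d=9$, so its charge $m(r)-3d/2$ is at most zero.
If $\ell\ge 6$, the charge is at most $d-\ell(d/2-3)\le 18-2d\le 0$.
So no charge is positive, a contradiction. This proves \ref{unav}.~\bbox

We will show in \ref{reduc} that if there is a counterexample, then some smallest counterexample contains none of the four.

\section{Avoiding a colour}

In this section $A$ is a set of colours, and colourings need not be proper.
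Let some of the edges of a graph $H$ have colours from $A$. Let $Y\subseteq V(H)$, and let $\pi$ be a permutation of $A$ that fixes every colour appearing on $\delta(Y)$.
An {\em exchange on $Y$} applies $\pi$ to the colours of the edges with both ends in $Y$.
At each vertex of $Y$, the colours of all incident edges are then transformed by $\pi$, and at other vertices nothing changes. So exchanges preserve proper colourings.
A path {\em avoids} a colour if none of its edges has that colour.

We begin in the dual. Let $D$ be a graph drawn in the sphere, with its edges coloured from $A$, and let $f$ be a vertex of $D$.
Let $\Delta$ be a closed disc bounded by a cycle $C$.
A {\em move in $\Delta$} applies, to the edges in the interior of $\Delta$, a permutation of $A$ that fixes the colours on $C$.
A colouring is {\em reachable in $\Delta$} if it can be obtained by a sequence of moves in discs contained in $\Delta$. Such moves do not alter $C$.

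We call $\Delta$ a {\em sector} if $C$ is the concatenation of three monochromatic paths $P_1,P_2,P_3$, where $P_1$ starts at $f$, $P_3$ ends at $f$, and $P_2$ does not contain $f$. The path $P_2$ may be a single vertex.
A {\em spoke} of $\Delta$ is a monochromatic path from $f$ to another vertex of $C$, otherwise drawn in the interior of $\Delta$, whose colour does not appear on $C$.
A colour is {\em clear} in $\Delta$ if it appears neither on $C$ nor on a spoke.

\begin{thm}\label{sector}
Let $|A|\ge 6$, let $\Delta$ be a sector, and let $i$ be a colour not on its boundary. Then $i$ is clear in some colouring that is reachable in $\Delta$.
\end{thm}
\Proof
We use induction on the number of edges in the interior of $\Delta$.
It suffices to make some colour clear, since one more move in $\Delta$ renames it $i$.
Note the following.

\step{1}{If $j$ is clear in a sector $\Delta'\subseteq\Delta$, then no spoke of $\Delta$ with colour $j$ has its first edge in $\Delta'$.}

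\noindent
Such an edge would lie in the interior of $\Delta'$. Following the spoke until it first meets the boundary of $\Delta'$ again would give a spoke of $\Delta'$ with colour $j$. This proves (1).

\medskip
Call a spoke {\em middle} if its end different from $f$ is in $P_2$. Otherwise call it {\em left} or {\em right}, according as that end is in $P_1$ or in $P_3$.
A left spoke $L$ and a subpath of $P_1$ bound a sector $\Delta_L\subseteq \Delta$. Similarly a right spoke $R$ and a subpath of $P_3$ bound a sector $\Delta_R$.

\step{2}{We may assume that no reachable colouring has a middle spoke.}

\noindent
A middle spoke $Q$ divides $\Delta$ into two sectors. Choose a colour $j$ not on $C\cup Q$, and make it clear in both, by induction. By (1), $j$ is then clear in $\Delta$. This proves (2).

\step{3}{We may assume that in every reachable colouring, no left spoke meets a right spoke except at $f$.}

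\noindent
Suppose that a left spoke $L$ and a right spoke $R$ have another common vertex.
Let $z$ be the last vertex of $L$ in $R$, and let $L'$ be the part of $L$ from $z$ onwards.
The end of $L'$ in $P_1$ is not in $\Delta_R$, so $L'$ meets $\Delta_R$ only at $z$.
Hence a subpath of $P_1$, the path $L'$, and the part of $R$ between $z$ and $f$ bound a sector $\Delta'\subseteq\Delta$.
The sectors $\Delta'$ and $\Delta_R$ have disjoint interiors, and together they contain the first edge of every spoke of $\Delta$.
At most five colours appear on $C\cup L\cup R$. Choose another colour $j$, and make it clear in $\Delta'$ and $\Delta_R$, by induction. By (1) it is clear in $\Delta$. This proves (3).

\medskip
The non-loop edges at $f$ inside $\Delta$ are ordered from $P_1$ to $P_3$.
Over all reachable colourings, choose a left spoke $L$ whose first edge is as late as possible.
Then, over all reachable colourings in which $L$ is a spoke, choose a right spoke $R$ whose first edge is as early as possible. Pass to a colouring in which both are spokes.
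(If no left spoke, or no right spoke, is available, omit the corresponding choice and all that refers to it.)

By (3), $\Delta_L$ and $\Delta_R$ have disjoint interiors.
Choose a colour $j$ not on $C\cup L\cup R$, and make it clear in both, by induction.
The new colouring is reachable, and $L$ is still a spoke.
So every left spoke has its first edge in $\Delta_L$, and every right spoke has its first edge in $\Delta_R$.
By (1) and (2), $j$ is clear in $\Delta$. This proves \ref{sector}.~\bbox

Here is the recolouring theorem.

\begin{thm}\label{avoid}
Let $H$ be a connected graph drawn in the plane, and let $s,t$ be distinct vertices incident with a common region.
Let some edges of $H$ have colours from $A$, where $|A|\ge 6$, and let $0\in A$.
Then there is a sequence of exchanges, on sets containing neither $s$ nor $t$, after which some path from $s$ to $t$ avoids some colour in $A\setminus\{0\}$.
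\end{thm}
\Proof
Add an edge $e$ between $s$ and $t$ in their common region. Take the dual graph on the sphere, and delete the duals of the uncoloured edges of $H$. Call the result $D$.
In $D$, the edge $e$ has distinct ends $f,g$.
A move in a closed disc not containing $e$ is an exchange on a set containing neither $s$ nor $t$.
If no $s$--$t$ path of $H$ avoids $i$, then some minimal cut of $H+e$ consists of $e$ and edges of colour $i$, and so $D$ has an $f$--$g$ path of colour $i$.
It is therefore enough to destroy all such paths for one colour $i\ne 0$.

We may assume that $D$ has a monochromatic $f$--$g$ path $P$, say of colour $j$. The cycle $P+e$ bounds two discs $\Delta_1,\Delta_2$.
For $h=1,2$, consider the monochromatic paths of colour other than $j$, from $f$ to another vertex of $P$, and otherwise drawn in the interior of $\Delta_h$.
Each of them, with a subpath of $P$, bounds a sector in $\Delta_h$ not containing $e$.
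Over all colourings obtainable by moves in subdiscs of $\Delta_h$ not containing $e$, choose such a path $Q_h$ whose first edge is as close to $e$ as possible, if there is one.
The choices for $h=1$ and $h=2$ are independent, so we may pass to a colouring that realizes both.

Choose a colour $i\ne 0$ not on $P\cup Q_1\cup Q_2$. By \ref{sector}, make it clear in the sectors cut off by $Q_1$ and $Q_2$.
An $f$--$g$ path of colour $i$ would have an initial segment of the kind considered above.
By the choice of $Q_1$ and $Q_2$, it would start in one of these sectors, and so would contain a spoke of that sector, which is impossible. This proves \ref{avoid}.~\bbox

\section{Reducibility}

A {\em band} in a plane graph is a sequence of parallel edges, each consecutive two of which bound a face.
The next statement converts \ref{avoid} into a statement about cuts.

\begin{thm}\label{release}
Let $J$ be a connected plane graph with edges coloured from a set of $d$ colours, so that in each cut all $d$ colours occur with the same parity.
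Let $B$ be a band of at least six edges with ends $s,t$ and with distinct colours. Let $A$ be the set of these colours, and let $0\in A$.
Suppose that no cut separating $s$ from $t$ has exactly one edge of every colour.
Then there is a sequence of exchanges, on sets containing neither $s$ nor $t$, after which the following holds for some $i\in A\setminus\{0\}$:
no cut separating $s$ from $t$ has exactly one edge of every colour other than $i$.
\end{thm}
\Proof
Let $K$ be the set of colours not in $A$. We only permute colours in $A$, and exchanges preserve the parity condition.
In the dual of $J$, the band $B$ is a path whose internal vertices have degree two; let its ends be $f,g$.
Every closed walk in the dual uses all $d$ colours with the same parity.

Call a dual path {\em rainbow} if its edges have distinct colours, all in $K$.
Let $U$ be the set of dual vertices that can be reached from $f$ by a rainbow path; so $f\in U$.
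If $g\in U$, then a rainbow path and $B$ form a closed walk using each colour of $A$ once, and hence using every colour once. This is contrary to the hypothesis, so $g\notin U$.

Call an edge of $J$ a {\em border} edge if exactly one of its dual ends is in $U$.
The border edges form a subgraph of $J$ with all degrees even, and exactly one of them is in $B$. So some $s$--$t$ path of $J\setminus B$ consists of border edges.
Form a subgraph of $J\setminus B$ from the edges with colours in $A$ and the border edges with colours in $K$, regarding the latter as uncoloured.
Let $H$ be its component containing $s$ and $t$.
Apply \ref{avoid} to $H$; its exchanges are also exchanges in $J$.
We obtain a colour $i\in A\setminus\{0\}$ and an $s$--$t$ path $P$ of $H$ avoiding $i$.

Suppose that some cut separating $s$ from $t$ now has exactly one edge of every colour other than $i$.
This cut includes $B$, and so it includes a dual cycle consisting of $B$ and an $f$--$g$ path $Q$.
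The path $Q$ uses each colour of $K$ at most once, and no colour of $A\setminus\{i\}$.
Let $z$ be its last vertex in $U$, and let $Q_0$ be a rainbow path from $f$ to $z$.

The closed walk formed by $Q_0$ and the part of $Q$ before $z$ omits some colour, and so uses every colour an even number of times.
Thus these two paths use the same colours from $K$.
If the edge of $Q$ after $z$ had its colour in $K$, it would extend $Q_0$ to a longer rainbow path, contrary to the choice of $z$. So that edge has colour $i$.

Now $Q_0$, the part of $Q$ after $z$, and $B$ form a dual cycle, that is, a cut separating $s$ from $t$.
Each of its edges with colour in $K$ has both dual ends in $U$ or neither, and so is not in $H$.
Hence all its edges in $H$ have colour $i$. But $P$ contains an edge of this cut, a contradiction. This proves \ref{release}.~\bbox

Let $G$ be a smallest counterexample, and let $x,u,v,y$ be the vertices of a path, in order, where $x,y$ are incident with a common region.
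To {\em switch} on this path, delete one edge $xu$ and one edge $vy$, add an edge parallel to $uv$, and draw a new edge $xy$, the {\em chord}, in that region. Call the result $G'$.
A cut loses two edges if it separates $\{u,v\}$ from $\{x,y\}$, gains two if it separates $\{x,u\}$ from $\{v,y\}$, and otherwise keeps its size.
By \ref{basic}, $G'$ is a planar $d$-graph.

Given a $d$-edge-colouring of $G'$, a {\em mate} for a colour $i$ is a set $X$ with $x,u\in X$ and $v,y\notin X$ such that $\delta_{G'}(X)$ has exactly one edge of every colour other than $i$.
The following is Guenin's observation (compare statement 5.1 of~\cite{ces}).

\begin{thm}\label{mates}
Suppose that $G'$ has a $d$-edge-colouring, in which the chord has colour $0$. Then
\begin{itemize}
\item no colour appears both on an edge $uv$ and on an edge $xy$;
\item no cut separating $\{x,u\}$ from $\{v,y\}$ has exactly one edge of every colour; and
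\item every colour other than $0$ has a mate.
\end{itemize}
\end{thm}
\Proof
If the first fails, replace those two edges by $xu$ and $vy$ to obtain a colouring of $G$.
If the second fails, the cut has odd sides and has $d-2$ edges in $G$.

For the third, let $F$ be the set of edges of colour $i\ne 0$. We may regard $F$ as a perfect matching of $G$.
Then $G\setminus F$ is not $(d-1)$-edge-colourable, and so is not a $(d-1)$-graph.
Thus some odd set $X$ has fewer than $d-1$ edges leaving it in $G\setminus F$, and by parity at most $d-3$.
In $G'\setminus F$, each of the other $d-1$ colours leaves $X$.
So the cut gains two edges in the switch, and each of those colours leaves $X$ exactly once. Hence $X$ or its complement is a mate. This proves \ref{mates}.~\bbox

\begin{thm}\label{switch}
Let $G$ be a smallest counterexample. In each of the following cases, switching on $x,u,v,y$ gives another smallest counterexample:
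\begin{itemize}
\item[(a)] $x,u,v,y$ are consecutive on a region of length at least four, and $m(uv)\ge 4$;
\item[(b)] $xuvy$ is a square, and $m(uv)+m(xy)\ge 4$;
\item[(c)] $uvy$ is a triangle, $ux$ and $uy$ are incident with another common region (in which the chord is drawn), and $m(uv)+m(uy)\ge 4$.
\end{itemize}
\end{thm}
\Proof
Suppose that $G'$ has a $d$-edge-colouring, with the chord coloured $0$.
In $G'$, identify $x$ with $u$, and $v$ with $y$, along the two deleted edges, and remove any loops.
This gives a connected plane graph $J$, with new vertices $s,t$.
Its cuts are cuts of $G'$, so they satisfy the parity condition of \ref{release}.

Let $B$ consist of the chord and the edges $uv$ of $G'$, together with the other edges $xy$ in case (b), and the edges $uy$ in case (c).
Then $B$ is a band of $J$ with at least six edges. Their colours are distinct, by the first statement of \ref{mates}.
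By the second statement we may apply \ref{release}.
It gives a $d$-edge-colouring of $G'$, with the chord still coloured $0$, in which some other colour has no mate.
This contradicts the third statement, and proves \ref{switch}.~\bbox

\begin{thm}\label{reduc}
If there is a smallest counterexample, then there is one containing none of Conf(1)--Conf(4).
\end{thm}
\Proof
We show first that most of the configurations occur in no smallest counterexample.

\step{1}{No smallest counterexample contains Conf(1), Conf(2), or a triangle with multiplicities $2,2,2$.}

\noindent
Choose a smallest counterexample and an edge $uv$ in it with $m(uv)$ as large as possible.
If $m(uv)\ge 4$, then (a) or (c) of \ref{switch} applies at a region incident with $uv$, and increases $m(uv)$, a contradiction.
So Conf(1) never occurs.
If Conf(2) occurs, then (b) or (c) gives a smallest counterexample containing Conf(1).
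Finally, applying (c) to a triangle with multiplicities $2,2,2$ turns it into a triangle with multiplicities $3,2,1$, which is Conf(2). This proves (1).

\step{2}{No smallest counterexample contains Conf(4).}

\noindent
Let $d=9$, and let $xuvyw$ be a pentagon with multiplicities summing to at least $14$.
By (1), we may label it so that $m(uv)=m(yw)=m(wx)=3$.
Switch on $x,u,v,y$. The resulting graph $G'$ contains Conf(1), so it has a $9$-edge-colouring by (1). Let the chord have colour $0$.

Let $C_1,C_2,C_3$ be the sets of colours on the edges $uv$, $yw$, $wx$ respectively.
They have sizes $4,3,3$, none contains $0$ (using \ref{mates}), and $C_2\cap C_3=\emptyset$. Hence
$$|C_1\cap C_2|+|C_1\cap C_3|\ge 2.$$
If a colour $i$ has a mate containing $w$, then $C_1\cap C_2\subseteq\{i\}$. If it has a mate not containing $w$, then $C_1\cap C_3\subseteq\{i\}$.
Eight colours have mates, so one of these two intersections is empty.
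The two cases are alike, and we assume that $C_1\cap C_3=\emptyset$. Then $|C_1\cap C_2|\ge 2$, so no mate contains $w$.

Form $J$ as in the proof of \ref{switch}, and in addition contract an edge $yw$ and remove loops.
The edges $uv$, the chord and the edges $wx$ form a band of eight edges with distinct colours.
By \ref{release}, we can recolour $G'$, changing no edge incident with a vertex of the pentagon, so that some colour $i\ne 0$ has no mate that omits $w$.
Since $C_1$ and $C_2$ are unchanged, $i$ has no mate at all, contrary to \ref{mates}. This proves (2).

\medskip
Now choose a smallest counterexample with as many pairs of multiplicity three as possible.
By (1) and (2), we need only exclude the case that $d=9$ and there is a triangle $uvy$ with $m(uv)=m(uy)=2$ and $m(vy)=1$.
The other five edges at $u$ go to at least two neighbours, by (1), and at most one of those neighbours receives three of them.
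So, exchanging $v$ and $y$ if necessary, we may assume that the vertex $x$ in \ref{switch}(c) has $m(ux)\le 2$.
Switching gives a smallest counterexample in which $uv$ has multiplicity three.
No pair of multiplicity three has been decreased, and none has been increased, by (1). This contradicts our choice, and proves \ref{reduc}.~\bbox

\noindent{\bf Proof of \ref{reg}.}\ \ The cases $d\le 8$ were quoted in the introduction.
For $d\ge 9$ we use induction on $d$. By \ref{unav} and \ref{reduc}, there is no smallest counterexample. This proves \ref{reg}.~\bbox

\section{The projective plane}

\noindent{\bf Proof of \ref{proj}.}\ \ We may assume that $d\ge 1$. Let $G$ be a $d$-graph drawn in the projective plane; then $|V(G)|$ is even.
Let $\tilde G$ be the preimage of $G$ under the two-fold covering map from the sphere.
It is a $d$-regular planar graph, in which each vertex and edge of $G$ has two lifts.

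\step{1}{$\tilde G$ is a $d$-graph.}

\noindent
Let $\tilde X\subseteq V(\tilde G)$ be odd, and let $X$ be the set of vertices of $G$ with exactly one lift in $\tilde X$. Then $X$ is odd.
Consider an edge $pq$ with $p\in X$ and $q\notin X$. The two lifts of $p$ are on different sides of $\delta(\tilde X)$, while those of $q$ are on the same side.
So one lift of the edge belongs to $\delta(\tilde X)$.
Hence $|\delta(\tilde X)|\ge|\delta(X)|\ge d$. This proves (1).

\step{2}{The image of a perfect matching $\tilde M$ of $\tilde G$, counted with multiplicity, is the sum of two perfect matchings of $G$.}

\noindent
The image has degree two at every vertex. So each of its components is an edge taken twice, or a cycle.
Let $C$ be one of these cycles. The edges of $\tilde M$ above $C$ form a perfect matching of the preimage of $C$.
If $C$ is two-sided, this preimage consists of two disjoint copies of $C$, and so $C$ has even length.
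Thus every odd cycle in the image is one-sided.
Any two one-sided cycles in the projective plane meet, so there is at most one odd cycle. Since $|V(G)|$ is even, there is none.
Splitting each component into two matchings proves (2).

\medskip
By (1) and \ref{reg}, the edges of $\tilde G$ can be partitioned into $d$ perfect matchings.
Apply (2) to each of them. Every edge of $G$ has two lifts, so it lies in exactly two of the resulting $2d$ perfect matchings. This proves \ref{proj}.~\bbox

\section{Graphs that are not regular}

When degrees may be less than $k$, we must join vertices that do not share a region. Three more colours suffice for this.

\begin{thm}\label{far}
Let $H$ be a connected planar graph with edges coloured from $A$, where $|A|\ge 9$. Let $s,t\in V(H)$ and $i\in A$.
Then there is a sequence of exchanges after which some path from $s$ to $t$ avoids $i$.
\end{thm}
\Proof
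Add two vertices of degree one, adjacent to $s$ and to $t$, and colour the new edges arbitrarily. We call the enlarged graph $H$ too.
Call $W\subseteq V(H)$ a {\em patch} if $W$ and its complement are connected and at most three colours appear on $\delta(W)$.

\step{1}{Let $W$ be a patch, let $p,q\in W$ have neighbours outside $W$, and let $j$ be a colour not on $\delta(W)$. Exchanges on subsets of $W$ can produce a $p$--$q$ path within $W$ that avoids $j$.}

\noindent
We may assume $p\ne q$. In the subgraph induced on $W$, both $p$ and $q$ are incident with the region containing the complement of $W$.
Regard the edges whose colours appear on $\delta(W)$ as uncoloured, and apply \ref{avoid} with the remaining colours.
A last exchange on $W$ renames the avoided colour $j$. This proves (1).

\step{2}{Let $(Z,Y,Z')$ be a partition of $V(H)$ into connected sets. Suppose that all edges between $Y$ and $Z$ have colour $a$, and all edges between $Y$ and $Z'$ have colour $a'$.
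Let $p,q\in Y$ have neighbours in $Z,Z'$ respectively, and let $j\ne a,a'$.
Exchanges on subsets of $Y$ can produce a $p$--$q$ path within $Y$ that avoids $j$.}

\noindent
We use induction on $|Y|$. It is enough to succeed for one colour $j\ne a,a'$.
Call a colouring {\em reachable} if it can be obtained by exchanges on subsets of $Y$.
A {\em barrier} is a partition $(Y_1,Y_2)$ of $Y$ into connected sets, with $p\in Y_1$ and $q\in Y_2$, such that all edges between $Y_1$ and $Y_2$ have the same colour.
If no $p$--$q$ path within $Y$ avoids $j$, then there is a barrier of colour $j$.

A barrier is {\em left} if $Y_2$ has a neighbour in $Z$, and {\em right} if $Y_1$ has a neighbour in $Z'$.
For a left barrier $Y_1$ is a patch, and for a right barrier $Y_2$ is a patch.

Suppose that a reachable colouring has a barrier, of colour $c$ say, that is both left and right, or neither.
Choose an edge $ww'$ with $w\in Y_1$ and $w'\in Y_2$, and a colour $j\ne a,a',c$.
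We can join $p$ to $w$ within $Y_1$, and $w'$ to $q$ within $Y_2$, avoiding $j$.
In the first case this follows from (1). In the second it follows by induction, applied to $(Z,Y_1,Y_2\cup Z')$ and $(Z\cup Y_1,Y_2,Z')$.
So we may assume that in every reachable colouring, each barrier has exactly one of the two types.

Next suppose that a reachable colouring has a left barrier $(Y_1,Y_2)$ of colour $c$ and a right barrier $(Y_1',Y_2')$ of colour $c'$, with $Y_1\cap Y_2'\ne\emptyset$.
Let $W$ be the vertex set of the component of $Y_2'\setminus Y_1$ that contains $q$.
Since $Y_2'$ is connected, every component of $Y_2'\setminus Y_1$ has a neighbour in $Y_1$.
Also, $Y_1$ and $V(H)\setminus Y_2'$ are connected and both contain $p$. So the complement of $W$ is connected.
Only the colours $a',c,c'$ can appear on $\delta(W)$, so $W$ is a patch.
Choose an edge from $Y_1$ to $W$ and a colour $j\ne a,a',c,c'$. Applying (1) to the disjoint patches $Y_1$ and $W$ gives the desired path.
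So we may assume that $Y_1\cap Y_2'$ is always empty.

Fix a path $P$ from $p$ to $q$ within $Y$.
Over all reachable colourings, choose a left barrier $(Y_1,Y_2)$ so that the last vertex $w$ of $P$ in $Y_1$ is as late as possible.
Over all reachable colourings in which this is still a barrier, choose a right barrier $(Y_1',Y_2')$ so that the first vertex $w'$ of $P$ in $Y_2'$ is as early as possible.
(If either choice is impossible, omit it.)
Pass to a colouring with both barriers, and choose $j$ different from $a,a'$ and the colours of the barriers.
By (1), applied to the disjoint patches $Y_1$ and $Y_2'$, we can join $p$ to $w$, and $w'$ to $q$, by paths avoiding $j$, while keeping both barriers.

The first of these paths extends to the vertex of $P$ after $w$, still avoiding $j$.
So a left barrier of colour $j$ would contradict the choice of $w$.
Similarly a right barrier of colour $j$ would contradict the choice of $w'$.
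Hence there is no barrier of colour $j$. This proves (2).

\medskip
Apply (2) with $Z,Z'$ consisting of the two added vertices. Delete those vertices, and permute all colours so that the avoided one is $i$. This proves \ref{far}.~\bbox

\noindent{\bf Proof of \ref{exact}.}\ \ For a graph $G$ of maximum degree at most $k$, form $G^+$ by adding a vertex $z$, joined to each $v\in V(G)$ by $k-\deg(v)$ edges.
Then $G$ is $k$-sparse if and only if $|\delta_{G^+}(X)|\ge k$ for all odd $X\subseteq V(G)$.
A $k$-edge-colouring of $G$ extends to $G^+$ so that every vertex other than $z$ sees each colour once.
In every cut of $G^+$, all colours then occur with the same parity.

Suppose that some $k$-sparse planar graph is not $k$-edge-colourable.
Choose one, $G$, with as few vertices as possible and, subject to that, with the largest multiplicity $\mu$ in $G^+$ as large as possible.
Then $G$ is connected and has at least three vertices.
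Some vertex has at most five neighbours in $G$, so $\mu\ge k/6$, and hence $\mu\ge 9$.

\step{1}{If $X\subseteq V(G)$ is odd and $3\le|X|<|V(G)|$, then $|\delta_{G^+}(X)|\ge k+2$.}

\noindent
Otherwise, by parity, this cut has exactly $k$ edges.
An odd component of the subgraph induced on $X$ accounts for all of them, and $G$ is connected; so $X$ is connected.
The subgraph induced on $X$, and the graph obtained by contracting $X$, are smaller $k$-sparse planar graphs, and so are $k$-edge-colourable.
In each of the two extended colourings, the $k$ edges of the cut have distinct colours.
After permuting colours they combine to colour $G$, a contradiction. This proves (1).

\medskip
Let $u,v$ be joined by $\mu$ edges in $G^+$, where $u\ne z$. We choose vertices $x,y$ as follows.
\begin{itemize}
\item If $v=z$, let $x$ be a neighbour of $u$ in $G$, and let $y=z$.
\end{itemize}
Otherwise we may assume that $u$ has a neighbour in $G$ other than $v$.
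\begin{itemize}
\item If $v$ is adjacent to $z$, let $x$ be such a neighbour, and let $y=z$.
\item If not, then $v$ also has at least two neighbours in $G$. Let $x,u,v,y$ be consecutive on the boundary walk of a region of the underlying simple graph of $G$.
If $x=y$, then $v$ has a third neighbour, since otherwise $\{u,v,x\}$ would span more than $k$ edges. In that event, replace $y$ by the neighbour of $v$ that is next to $x$ in the cyclic order at $v$ and is different from $u$.
\end{itemize}
In the last case $x$ and $y$ are distinct and incident with a common region.

In $G^+$, delete an edge $xu$ and, unless $v=z$, an edge $vy$. Add an edge $uv$ and a chord $xy$.
The result is $(G')^+$ for a planar graph $G'$ on $V(G)$.
A cut loses edges only if it separates $\{u,v\}$ from $\{x,y\}$, and then it loses two. So $G'$ is $k$-sparse, by (1).
By the choice of $\mu$, it has a $k$-edge-colouring, which we extend to $(G')^+$.
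From now on, cuts are taken in $(G')^+$.

Let $B$ be the set of edges between $u$ and $v$, let $A$ be their set of colours, and let $K$ be the set of all other colours. Thus $|A|\ge 10$.
The colour of the chord is in $K$, since otherwise we could undo the switch and colour $G$.
Call $Y\subseteq V(G)\cup\{z\}$ {\em separating} if $x,u\in Y$ and $v,y\notin Y$.

\step{2}{In every colouring of $(G')^+$ with the chord coloured from $K$, and for every $i\in A$, some separating set $Y$ has exactly one edge of each colour other than $i$ in $\delta(Y)$.}

\noindent
The class $F$ of colour $i$ does not contain the chord, so we may regard it as a set of edges of $G^+$.
Deleting $F$ from $G$ leaves a planar graph of maximum degree at most $k-1$ that is not $(k-1)$-edge-colourable. By hypothesis it is not $(k-1)$-sparse.
So some odd $X\subseteq V(G)$ has at most $k-3$ edges leaving it in $G^+\setminus F$.
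As in the proof of \ref{mates}, this cut gains two edges in the switch, and has one edge of each other colour. One of its sides is separating. This proves (2).

\medskip
Fix distinct colours $0,1\in A$. We will recolour only edges that are not in $B$ and have colours in $A\setminus\{0\}$; call these edges {\em active}.
Let $\mathcal L$ be the family of separating sets $Y$ such that $\delta(Y)$ has exactly one edge of each colour in $K\cup\{0\}$.
This family does not change when active edges are recoloured.

\step{3}{$\mathcal L$ is closed under union and intersection, and $\delta(Y)$ contains an active edge for each $Y\in\mathcal L$.}

\noindent
Let $Y,Y'\in\mathcal L$. The only edge of colour $0$ in $\delta(Y)\cup\delta(Y')$ is the one in $B$.
So each of $\delta(Y\cap Y')$ and $\delta(Y\cup Y')$ has exactly one edge of colour $0$, and hence an odd number of every colour.
By submodularity, the two cuts together have at most two edges of each colour in $K$. So both sets are in $\mathcal L$.

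For the second claim, the side of $\delta(Y)$ not containing $z$ is odd, and the cut gained two edges in the switch. So $|\delta(Y)|\ge k+2$.
Only $k$ of its edges are in $B$ or have colours in $K\cup\{0\}$. This proves (3).

\medskip
Write $p\rightarrow q$ if every member of $\mathcal L$ containing $p$ contains $q$.
Let $H$ be the graph of active edges, with $z$ split into vertices of degree one, one for each active edge at $z$. Then $H$ is planar.
We say that a component of $H$ contains $z$ if it contains one of these copies.
A {\em route} is a sequence of vertices $p_0,\ldots,p_n$ with $p_0=u$ such that, for each $h<n$, either $p_h\rightarrow p_{h+1}$ or some component of $H$ contains both $p_h$ and $p_{h+1}$.

\step{4}{Some route ends at $v$.}

\noindent
Let $R$ be the set of ends of routes, and suppose that $v\notin R$.
Each $p\in R$ belongs to some member of $\mathcal L$, since otherwise $p\rightarrow v$.
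By (3) there is a smallest such member, and it is contained in $R$.
So $R$ is a union of members of $\mathcal L$, and hence $R\in\mathcal L$.
But no active edge leaves $R$, contrary to (3). This proves (4).

\medskip
Take a shortest route from $u$ to $v$. No component of $H$ is used for two of its steps.
For each step that uses a component, apply \ref{far} to that component with the colours $A\setminus\{0\}$, so that the two ends of the step become joined by a path avoiding colour $1$.
After these exchanges, every vertex other than $z$ still sees each colour once.

Apply (2) with $i=1$. The resulting set $Y$ belongs to $\mathcal L$, and all active edges in $\delta(Y)$ have colour $1$.
Since $u\in Y$ and $v\notin Y$, some step of the route has $p_h\in Y$ and $p_{h+1}\notin Y$.
Then $p_h\rightarrow p_{h+1}$ is false, so these two vertices are joined by a path of active edges avoiding $1$.
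That path has an edge in $\delta(Y)$, a contradiction. This proves \ref{exact}.~\bbox

We finish with some consequences and limits.
By the theorem of Ellingham and Goddyn~\cite{eg}, \ref{reg} implies that planar $d$-graphs are $d$-edge-choosable.
By the equivalences of Ma, Steffen, Wolf and Zhang~\cite{mswz}, it extends to $d$-graphs with no $K_5$ minor, and to those with no $K_{3,3}$ minor.

We have not tried to optimize the number $48$.
The real limitation is that \ref{avoid} needs six colours, while removing one colour at a time eventually leads to graphs with few colours.
For regular planar graphs those cases had already been settled. For \ref{conjexact} they remain open, and by \ref{exact} the cases $k\le 48$ are all that is missing.

\begin{thebibliography}{99}
\bibitem{ah} K. Appel, W. Haken and J. Koch, ``Every planar map is four colorable, Parts I and II'', {\em Illinois J. Math.} 21 (1977), 429--567.
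\bibitem{cjz} G. Chen, G. Jing and W. Zang, ``Proof of the Goldberg--Seymour conjecture on edge-colorings of multigraphs'', {\em J. Combinatorial Optimization} 50 (2025), article 23.
\bibitem{cs} L. Chen and S. Shan, ``A characterization of edge-chromatic 3-critical graphs'', arXiv:2606.27131.
\bibitem{ceks} M. Chudnovsky, K. Edwards, K. Kawarabayashi and P. Seymour, ``Edge-colouring seven-regular planar graphs'', {\em J. Combinatorial Theory, Ser. B} 115 (2015), 276--302.
\bibitem{ces} M. Chudnovsky, K. Edwards and P. Seymour, ``Edge-colouring eight-regular planar graphs'', {\em J. Combinatorial Theory, Ser. B} 115 (2015), 303--338; arXiv:1209.1176.
\bibitem{dkk} Z. Dvo\v{r}\'ak, K. Kawarabayashi and D. Kr\'al', ``Packing six $T$-joins in plane graphs'', {\em J. Combinatorial Theory, Ser. B} 116 (2016), 287--305.
\bibitem{eg} M. N. Ellingham and L. Goddyn, ``List edge colourings of some 1-factorable multigraphs'', {\em Combinatorica} 16 (1996), 343--352.
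\bibitem{guenin} B. Guenin, ``Packing $T$-joins and edge-colouring in planar graphs'', manuscript.
\bibitem{inoue} Y. Inoue, K. Kawarabayashi, A. Miyashita, B. Mohar and T. Sonobe, ``Three-edge-coloring projective planar cubic graphs: a generalization of the four color theorem'', {\em Proc. 65th IEEE Symposium on Foundations of Computer Science} (2024).
\bibitem{mswz} Y. Ma, E. Steffen, I. H. Wolf and J. Zhang, ``Some conjectures on $r$-graphs and equivalences'', arXiv:2411.01753.
\bibitem{marcotte} O. Marcotte, ``Optimal edge-colourings for a class of planar multigraphs'', {\em Combinatorica} 21 (2001), 361--394.
\bibitem{rsst} N. Robertson, D. Sanders, P. Seymour and R. Thomas, ``The four-colour theorem'', {\em J. Combinatorial Theory, Ser. B} 70 (1997), 2--44.
\bibitem{sz} D. Sanders and Y. Zhao, ``Planar graphs of maximum degree seven are class I'', {\em J. Combinatorial Theory, Ser. B} 83 (2001), 201--212.
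\bibitem{multi} P. Seymour, ``On multi-colourings of cubic graphs, and conjectures of Fulkerson and Tutte'', {\em Proc. London Math. Soc.} 38 (1979), 423--460.
\bibitem{exact} P. Seymour, ``Some unsolved problems on one-factorizations of graphs'', in {\em Graph Theory and Related Topics}, Academic Press, 1979, 367--368.
\bibitem{sp} P. Seymour, ``Colouring series-parallel graphs'', {\em Combinatorica} 10 (1990), 379--392.
\bibitem{zhang} L. Zhang, ``Every planar graph with maximum degree 7 is of class 1'', {\em Graphs and Combinatorics} 16 (2000), 467--495.
\end{thebibliography}
\end{document}
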